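\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\stay}{\mathrm{stay}}
\newcommand{\send}{\mathrm{send}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{An Improved Approximation for Capacitated Facility Location,\\ and Dependent Rounding for Hard Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In metric facility location with hard capacities, each facility has its own opening cost and its own capacity, and may be opened at most once. The best approximation ratio for this problem has been $5$ since the work of Bansal, Garg and Gupta in 2012. We improve it to $3.294$. Our algorithm is a local search on a potential that charges twice for the used part of a facility and once for its idle part. With this potential, it suffices to close one facility at a time. Replacing the closed facility requires buying an exact amount of capacity while collecting a submodular saving in connection cost. We do this by weighted dependent rounding, which meets the capacity requirement with probability one.
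\end{abstract}

\section{Introduction and High-Level Details}

We study a classical location problem with hard capacities, together with a rounding procedure that is suited to such constraints. Byrka, Pensyl, Rybicki, Srinivasan and Trinh \cite{bprst} developed weighted dependent rounding for use in $k$-median. They ended by noting the slower progress on capacitated problems, and suggested that dependent rounding might help to satisfy capacities with probability one.

The contrast between the two kinds of problem has since grown. Recent preprints reach the hardness thresholds of uncapacitated $k$-median \cite{openai} and uncapacitated facility location \cite{hmm}, while the ratio for capacitated facility location has not moved in fourteen years. We reduce that ratio from $5$ to $3.294$, using the rounding of \cite{bprst} as a subroutine. Sections \ref{subsec:cfl} and \ref{subsec:dep} describe the algorithm and the rounding problem, respectively.

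\subsection{The capacitated facility location problem}
\label{subsec:cfl}

\begin{definition}
\textbf{(Capacitated facility location)} We are given a set $\F$ of $m$ facilities, a set $\J$ of $n$ clients, and a metric $d_0$ on $\F\cup\J$. Facility $i$ has an opening cost $f_i\ge 0$ and an integer capacity $u_i\ge 1$, with $\sum_i u_i\ge n$. A solution is a set $S\subseteq\F$ and an assignment $\sigma:\J\to S$ that sends at most $u_i$ clients to each $i\in S$. Its cost is $\sum_{i\in S}f_i+\sum_{j\in\J}d_0(j,\sigma(j))$. The least cost of a solution is denoted $\OPT$.
\end{definition}

The natural LP relaxation has unbounded integrality gap, and the best algorithms use local search. Korupolu, Plaxton and Rajaraman \cite{kpr} gave the first constant ratio when all capacities are equal. It was lowered by Chudak and Williamson \cite{cw}, and then to $3+\eps$ by Aggarwal et al.\ \cite{aggarwal}. When all opening costs are equal, Friggstad and Wu \cite{fw} recently obtained $3+\eps$ as well.

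For the general problem, P\'al, Tardos and Wexler \cite{ptw} gave a ratio of $8.53+\eps$. This was improved to $7.88+\eps$ by Mahdian and P\'al \cite{mp}, to $5.83+\eps$ by Zhang, Chen and Ye \cite{zcy}, and to $5+\eps$ by Bansal, Garg and Gupta \cite{bgg}. The last of these is still the best known bound; see \cite{fw}. Stronger LP relaxations also give constant ratios \cite{ass}, currently $9.093$ \cite{kao}. The uncapacitated case is hard to approximate within $1.463$ \cite{gk}.

In this paper we prove the following. Here $N$ is the size of the input.

\begin{theorem}
\label{thm:main}
Let $\rho=\frac2e+\sqrt{6+\frac{4}{e^2}}<3.2934$. For every $\eps\in(0,1)$ there is a randomized algorithm for capacitated facility location that runs in time $N^{O(1/\eps)}$ and always returns a feasible solution. With probability at least $1-e^{-N}$, this solution costs at most $(\rho+\eps)\OPT$.
\end{theorem}

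The algorithms of \cite{ptw,mp,zcy,bgg} search on a scaled version of the true cost. To get rid of many small, expensive facilities, they must close them together and open one large facility. To get rid of a large one, they may have to open many small ones. Instances that mix the two patterns force the analysis to open each facility of the optimum several times.

We avoid the first pattern by changing the objective. Let $p_i=f_i/u_i$. If $i$ serves $\ell_i$ clients, then $f_i$ is the sum of a \emph{used part} $p_i\ell_i$ and an \emph{idle part} $p_i(u_i-\ell_i)$. Our potential counts the used part twice: a client assigned to $i$ pays $p_i$ in addition to its distance, although $f_i$ has already been paid. Taking a client away from an expensive facility is now rewarded even if that facility stays open. As a result, moves that add a single facility bound both the connection cost and the used parts. The price $f_i/u_i$ is familiar from the reductions of soft capacities to the uncapacitated problem \cite{jv,myz}. Searching on a modified objective is also an established idea \cite{kmsv}, and was applied to $k$-median in \cite{cghos}.

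It remains to bound the idle parts. For this we try to close each open facility, and weight the resulting inequality by the fraction of its capacity that is idle. Two open facilities whose clients go to the same optimal facility $o$ are close to each other, so each can host some clients of the other. The facilities that cannot find enough room in this way must open $o$. We show that \emph{their idle fractions sum to less than one}. Thus the closing moves open each optimal facility at most once in total. This extends the capturing argument of Arya et al.\ \cite{arya} for the uncapacitated problem.

\subsection{Dependent rounding with a hard demand and a submodular gain}
\label{subsec:dep}

Closing one facility $s$ may still require opening many. P\'al, Tardos and Wexler \cite{ptw} choose them by solving a knapsack problem, in which every client travels first to $s$ and then on to its new facility. This estimate is too pessimistic for us, since a client that lies close to its new facility gains by going there directly. These gains are submodular, because two new facilities may compete for the same client. Meanwhile the new facilities must have enough total capacity, with no error at all.

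In Section \ref{sec:round} we solve this problem in general form. The procedure buys exactly the required capacity. In expectation it collects a $1-1/e$ fraction of the gain of any integral purchase, and pays the cost of that purchase plus one extra fixed cost. It combines the continuous greedy method \cite{ccpv}, in Feldman's version for a submodular function plus a linear one \cite{feldman} (see also \cite{svw}), with the weighted dependent rounding of \cite{bprst}. We give a full proof, since here the size of each item is also a decision.

\subsection{Perspective}

The main contribution is the potential function and its analysis, which together replace the several kinds of multi-facility exchange in earlier work by a single kind. The rounding procedure is assembled from known tools. Its role is to let a closing move keep most of its saving in connection cost while respecting the capacities exactly. We do not determine the approximation threshold of the problem, and we do not improve the ratio $3+\eps$ in the two uniform special cases.

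\section{Dependent rounding for buying capacity}
\label{sec:round}

This section does not refer to facility location, and its notation is local. We have a set $U$ of $m$ items and an integer demand $r\ge1$. Item $o$ has an integer capacity $u_o\ge1$, a fixed cost $\phi_o\ge0$, and a unit cost $\lambda_o$ of either sign. We assume $\sum_o u_o\ge r$. Let
\[
\A=\Big\{a\in\mathbb{Z}^U:\ 0\le a_o\le u_o,\ \sum_o a_o=r\Big\},
\qquad
\Lambda(a)=\sum_{o:\,a_o>0}\phi_o+\sum_o\lambda_oa_o .
\]
We write $a\vee b$ and $a\wedge b$ for the coordinatewise maximum and minimum. The vector $a[o\gets k]$ is $a$ with coordinate $o$ replaced by $k$.

\begin{definition}
\textbf{(Gain function)} A gain function with bound $M$ is a nondecreasing, concave function $G:\mathbb{R}_{\ge0}^U\to[0,M]$ such that $G(0)=0$ and $G(a\vee b)+G(a\wedge b)\le G(a)+G(b)$ for all $a,b$.
\end{definition}

We are given an oracle for such a function $G$, and an accuracy $\zeta\in(0,1)$. The goal is to find a purchase $a$ of total size exactly $r$ for which $G(a)-\Lambda(a)$ is large. The output need not be integral.

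\subsection{The {\sc DepRound} subroutine}

We use the procedure {\sc DepRound} of \cite[Section 2]{bprst}, which builds on \cite{as,srin}. Its input is a vector in $[0,1]^U$ and a positive weight for each coordinate. It performs fewer than $m$ random steps and has the following properties.
\begin{description}
\item[(D1)] Each step changes at most two coordinates, keeps them in $[0,1]$, and preserves the weighted sum of the coordinates with probability one.
\item[(D2)] Each step preserves the conditional expectation of every coordinate.
\item[(D3)] In the final vector, at most one coordinate is not in $\{0,1\}$.
\end{description}

\subsection{Main algorithm: {\sc Buy}}

Let $T=\lceil 2m^2/\zeta\rceil$ and $\omega_t=(1-1/T)^{T-t}$. The algorithm chooses vectors $a^1,\dots,a^T\in\A$ in turn. Given the first $t$ of them, let $A^t$ be a random vector with independent coordinates: $A^t_o$ takes each of the values $a^1_o,\dots,a^t_o$ with probability $1/T$, and is $0$ with the remaining probability. Define
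\[
\Gamma_t=\E[G(A^t)],\qquad
W_t(o,k)=\E\big[G(A^{t-1}[o\gets k])-G(A^{t-1}[o\gets 0])\big].
\]
In these two expectations the vectors already chosen are held fixed.

\begin{algorithm}[h]
\caption{{\sc Buy}}
\begin{algorithmic}[1]
\FOR{$t=1,\dots,T$}
\STATE For all $o$ and $1\le k\le\min\{u_o,r\}$, let $\widehat W_t(o,k)$ estimate $W_t(o,k)$ by an average of $\lceil(4mr/\zeta)^2\rceil$ independent samples. Let $\widehat W_t(o,0)=0$.
\STATE Choose $a^t\in\A$ to maximize $\omega_t\sum_o\widehat W_t(o,a^t_o)-\Lambda(a^t)$. \label{line:dp}
\ENDFOR
\STATE Let $y_o$ be the fraction of indices $t$ with $a^t_o>0$. Discard the items with $y_o=0$.
\STATE Let $\bar a_o$ be the average of the positive values among $a^1_o,\dots,a^T_o$.
\STATE Let $X$ be the output of {\sc DepRound} on the vector $y$ with weights $\bar a$.
\STATE \textbf{Return} $a$, where $a_o=\bar a_oX_o$, and $a_o=0$ for discarded items.
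\end{algorithmic}
\end{algorithm}

The objective in line \ref{line:dp} is a sum of functions of single coordinates. It can therefore be maximized exactly by dynamic programming in $O(mr^2)$ steps.

\subsection{The greedy phase}

\begin{lemma}
\label{lem:greedy}
For every $a^*\in\A$,
\[
\E\Big[\Gamma_T-\frac1T\sum_{t=1}^T\Lambda(a^t)\Big]\ \ge\ \Big(1-\frac1e\Big)G(a^*)-\Lambda(a^*)-\zeta M .
\]
\end{lemma}

\begin{proof}
For any vector $A\ge0$, monotonicity and submodularity give
\[
G(a^*)-G(A)\le\sum_o\big(G(A[o\gets\max\{A_o,a^*_o\}])-G(A)\big)
\le\sum_o\big(G(A[o\gets a^*_o])-G(A[o\gets0])\big).
\]
Taking $A=A^{t-1}$ and averaging,
\begin{equation}
\label{eq:witness}
\sum_oW_t(o,a^*_o)\ge G(a^*)-\Gamma_{t-1}.
\end{equation}

Next, pass from the law of $A^{t-1}$ to that of $A^t$ one coordinate at a time. For coordinate $o$, we move probability $1/T$ from the value $0$ to the value $a^t_o$. At that moment the joint law of the other coordinates is within total variation distance $m/T$ of their law in $A^{t-1}$. Every marginal gain lies in $[0,M]$, so the expectation of $G$ rises by at least $(W_t(o,a^t_o)-mM/T)/T$. Hence
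\begin{equation}
\label{eq:step}
\Gamma_t-\Gamma_{t-1}\ge\frac1T\sum_oW_t(o,a^t_o)-\frac{m^2M}{T^2}.
\end{equation}

Let $e_t=\sum_{o,k}|\widehat W_t(o,k)-W_t(o,k)|$. There are at most $mr$ estimates, each with standard deviation at most $\zeta M/(4mr)$, so $\E[e_t]\le\zeta M/4$. By the choice of $a^t$ and by (\ref{eq:witness}),
\[
\omega_t\sum_oW_t(o,a^t_o)\ge\omega_t\big(G(a^*)-\Gamma_{t-1}\big)-\Lambda(a^*)+\Lambda(a^t)-2e_t .
\]
Since $\omega_{t-1}=(1-1/T)\omega_t$, this and (\ref{eq:step}) yield
\begin{align*}
\omega_t\Gamma_t-\omega_{t-1}\Gamma_{t-1}
&=\omega_t(\Gamma_t-\Gamma_{t-1})+\frac{\omega_t\Gamma_{t-1}}{T}\\
&\ge\frac1T\big(\omega_tG(a^*)-\Lambda(a^*)+\Lambda(a^t)-2e_t\big)-\frac{m^2M}{T^2}.
\end{align*}
Sum over $t$ and take expectations. The lemma follows because $\Gamma_0=0$, $\omega_T=1$, $m^2/T\le\zeta/2$, and $\frac1T\sum_t\omega_t=1-(1-1/T)^T\ge1-1/e$.
\end{proof}

\subsection{The rounding phase}

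\begin{lemma}
\label{lem:round}
Fix $a^1,\dots,a^T$. The output always satisfies $0\le a_o\le u_o$ and $\sum_oa_o=r$. Moreover,
\[
\E[G(a)]\ge\Gamma_T\qquad\text{and}\qquad \E[\Lambda(a)]\le\frac1T\sum_{t}\Lambda(a^t)+\max_o\phi_o .
\]
\end{lemma}

\begin{proof}
We have $\bar a_o\le u_o$ and $\sum_o\bar a_oy_o=\frac1T\sum_t\sum_oa^t_o=r$, so the first assertion follows from (D1). By (D3),
\[
\Lambda(a)\le\sum_o(\phi_o+\lambda_o\bar a_o)X_o+\max_o\phi_o .
\]
By (D2), the sum on the right has expectation $\sum_o(\phi_o+\lambda_o\bar a_o)y_o=\frac1T\sum_t\Lambda(a^t)$.

Let $\widehat G(x)$ be the expected value of $G$ when each coordinate $o$ independently equals $\bar a_o$ with probability $x_o$, and is $0$ otherwise. Replacing each $A^T_o$ by its conditional mean, given whether it is positive, cannot decrease the expectation of the concave function $G$. Thus $\widehat G(y)\ge\Gamma_T$.

The function $\widehat G$ is multilinear, and its mixed second derivatives are nonpositive by submodularity. By (D1), a step of {\sc DepRound} moves along a line on which one coordinate rises and another falls, so $\widehat G$ is convex on that line. By (D2) and Jensen's inequality, $\E[\widehat G(X)]\ge\widehat G(y)$. Finally, $G(a)\ge\widehat G(X)$ by concavity in the one coordinate that may be fractional.
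\end{proof}

The two lemmas combine to give the main result of this section.

\begin{theorem}
\label{thm:buy}
{\sc Buy} uses a number of steps and oracle calls polynomial in $m$, $r$ and $1/\zeta$. Its output always satisfies $0\le a_o\le u_o$ and $\sum_oa_o=r$. For every $a^*\in\A$,
\[
\E[G(a)-\Lambda(a)]\ge\Big(1-\frac1e\Big)G(a^*)-\Lambda(a^*)-\max_o\phi_o-\zeta M .
\]
\end{theorem}

\section{Improved local search algorithm}
\label{sec:ls}

\subsection{Preliminaries}

Fix a rational $\theta\in[4/5,1]$, to be chosen at the end, and let $d=d_0/\theta$. All distances below are measured in $d$. For $S\subseteq\F$ we write $f(S)=\sum_{i\in S}f_i$ and $u(S)=\sum_{i\in S}u_i$. Recall that $p_i=f_i/u_i$.

\begin{definition}
\textbf{(Potential)} For $S\subseteq\F$ with $u(S)\ge n$, let
\[
\Phi(S)=f(S)+\min_\sigma\sum_{j\in\J}\big(d(j,\sigma(j))+p_{\sigma(j)}\big),
\]
where $\sigma$ ranges over assignments to $S$ that respect the capacities. We call the sum the \emph{priced cost} of $\sigma$.
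\end{definition}

The minimum is a transportation problem. It can be computed in polynomial time, and allowing fractional assignments does not change its value.

For the current set $S$, let $\sigma$ attain the minimum. Let $\ell_i$ be the number of clients that $\sigma$ assigns to $i$, with $\ell_i=0$ for $i\notin S$. We use the notation
\[
F=f(S),\qquad C=\sum_jd(j,\sigma(j)),\qquad \mu_i=\frac{\ell_i}{u_i},\qquad \nu_i=1-\mu_i .
\]
The true cost of $(S,\sigma)$ is $F+\theta C$. Since $\sum_ip_i\ell_i\le F$,
\begin{equation}
\label{eq:sandwich}
F+\theta C\le F+C\le\Phi(S)\le2(F+\theta C).
\end{equation}
We also set $q=\lceil1/\eps\rceil$, $\xi=\eps/(8m)$, and $\delta=\xi\Phi(S)$.

\subsection{Main algorithm}

We first describe a single attempt to close a facility $s\in S$. It has two parameters. The integer $r\in\{0,\dots,\ell_s\}$ is the load to be placed on new facilities. The set $E\subseteq\F\setminus S$, of size at most $q$, is a guess of the most expensive new facilities. The candidates for opening are
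\[
U=\big\{o\in\F\setminus S:\ d(s,o)\le3\Phi(S),\ \text{and either } o\in E\text{ or } f_o\le f(E)/q\big\}.
\]
The attempt is skipped if $u(S\setminus\{s\})<n-r$ or $u(U)<r$. For $o\in U$, let $\phi_o=0$ if $o\in E$ and $\phi_o=f_o$ otherwise. Let
\[
\lambda_o=d(s,o)+p_o-p_s .
\]
This bounds the increase in priced cost when any client is moved from $s$ to $o$.

Buying a unit of capacity at $o$ prepays $\lambda_o$, and a client that goes to $o$ directly has this amount refunded. Accordingly, let $k_{ij}=d(i,j)+p_i$ for $i\in S$, and $k_{oj}=d(o,j)+p_o-\lambda_o$ for $o\in U$. For $a\in\mathbb{R}^U_{\ge0}$, define $h(a)$ as the value of the following LP, in variables $x_{ij}\ge0$ with $i\in S\cup U$ and $j\in\J$:
\begin{align*}
\text{minimize}\quad&\textstyle\sum_{i,j}k_{ij}x_{ij}\\
\text{subject to}\quad&\textstyle\sum_ix_{ij}=1&&\forall j\in\J,\\
&\textstyle\sum_jx_{ij}\le u_i&&\forall i\in S\setminus\{s\},\\
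&\textstyle\sum_jx_{oj}\le a_o&&\forall o\in U,\\
&\textstyle\sum_{i\in S\setminus\{s\}}\sum_jx_{ij}=n-r.
\end{align*}
The last constraint says that $s$ and $U$ together carry load exactly $r$.

\begin{claim}
\label{claim:gain}
$G(a):=h(0)-h(a)$ is a gain function with bound $M=6n\Phi(S)$.
\end{claim}

The proof is in Appendix \ref{app:gain}. The attempt {\sc Close}$(s,r,E)$ runs {\sc Buy} on these data with $\zeta=\xi/(6n)$, so that $\zeta M=\delta$. If $r=0$, it simply takes $a=0$. It returns
\[
S'=(S\setminus\{s\})\cup\{o\in U:a_o>0\}.
\]

\begin{lemma}
\label{lem:feasible}
The set $S'$ always satisfies $u(S')\ge n$, and
\[
\Phi(S')\le F-f_s+f(E)+h(a)+\Lambda(a).
\]
\end{lemma}

\begin{proof}
Let $x$ attain $h(a)$. Since $\sum_oa_o=r$, the load of $s$ in $x$ is exactly $\sum_o(a_o-\sum_jx_{oj})$. Move this load to $U$ so that each $o$ ends with load $a_o\le u_o$. This gives a feasible fractional assignment to $S'$.

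A unit of client $j$ that $x$ assigned to $o$ has priced cost $k_{oj}+\lambda_o$. A unit moved from $s$ to $o$ has priced cost at most $k_{sj}+\lambda_o$. The total is therefore at most $h(a)+\sum_o\lambda_oa_o$. The new facilities cost at most $f(E)+\sum_{o:a_o>0}\phi_o$.
\end{proof}

The main algorithm follows. The parameter $K$ is polynomial in $N$ and $1/\eps$, and is fixed in Appendix \ref{app:time}.

\begin{algorithm}[h]
\caption{{\sc LocalSearch}}
\begin{algorithmic}[1]
\STATE $S\gets\F$.
\WHILE{$\Phi(S)>0$}
\STATE Form the candidate $S\cup\{o\}$ for every $o\notin S$.
\STATE For every $s$, $r$ and $E$, form candidates by $\lceil K/\xi\rceil$ independent runs of {\sc Close}$(s,r,E)$.
\STATE If some candidate $S'$ has $\Phi(S')<\Phi(S)-\delta$, set $S\gets S'$. Otherwise leave the loop.
\ENDWHILE
\STATE \textbf{Return} $S$ and an assignment $\sigma$ of least priced cost.
\end{algorithmic}
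\end{algorithm}

If $\Phi(S)=0$, the output has cost zero. From now on we assume $\Phi(S)>0$.

\subsection{Comparison with an optimal solution}

Fix an optimal solution $(O,\sigma^*)$, with loads $\ell^*_i$. Let $F^*=f(O)$ and $C^*=\sum_jd(j,\sigma^*(j))$, so that $\OPT=F^*+\theta C^*$.

We use the path decomposition that is standard for this problem \cite{kpr,cw,ptw}. Form a directed multigraph on $\F$ with an arc from $\sigma(j)$ to $\sigma^*(j)$ for each client $j$. Partition its arcs into cycles, loops included, and simple paths. Do this so that $\max\{\ell_i-\ell^*_i,0\}$ paths start at $i$ and $\max\{\ell^*_i-\ell_i,0\}$ paths end at $i$. Every vertex of a cycle, and every internal vertex of a path, lies in $S\cap O$. Exactly $\ell_s$ paths start at each $s\in S\setminus O$.

For a path or cycle $P$, let $c(P)$ and $c^*(P)$ be the total distances of its clients under $\sigma$ and $\sigma^*$. A path $P$ starts at some $s(P)\in S$ and ends at some $o(P)\in O$. By the triangle inequality,
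\begin{equation}
\label{eq:tri}
d(s(P),o(P))\le c(P)+c^*(P).
\end{equation}
Define
\[
g(P)=c(P)+p_{s(P)}-c^*(P).
\]
Let $\PP_o$ be the set of paths that end at $o$, and $\PP_{so}$ the set of those from $s$ to $o$.

To \emph{shift} $P$ is to reassign each of its clients $j$ to $\sigma^*(j)$. For a path, this moves one unit of load from $s(P)$ to $o(P)$ and changes the priced cost by $p_{o(P)}-g(P)$.

To \emph{send} a path $P$ to a facility $s'\in S$ is to shift it, except that its last client goes to $s'$. This moves one unit of load from $s(P)$ to $s'$ and changes the priced cost by at most
\[
\send(P,s'):=d(o(P),s')+p_{s'}-g(P).
\]
Different paths contain different clients, so these operations can be combined freely.

\begin{lemma}
\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(a)] Every cycle $P$ has $c(P)\le c^*(P)$.
\item[(b)] If $P'\in\PP_{s'o}$, then $d(o,s')+p_{s'}\le g(P')+2c^*(P')$.
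\item[(c)] If $P,P'\in\PP_o$ and $s(P')$ has spare capacity, then $g(P)\le g(P')+2c^*(P')$.
\item[(d)] If $o\in O\cap S$, then $\sum_{P\in\PP_o}g(P)\le f_o$.
\item[(e)] If $o\in O\setminus S$ and $\Phi(S\cup\{o\})\ge\Phi(S)-\delta$, then $\sum_{P\in\PP_o}g(P)\le2f_o+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Shifting a cycle changes no load, so (a) follows from the optimality of $\sigma$. Part (b) restates (\ref{eq:tri}). In (c), sending $P$ to $s'=s(P')$ is feasible, so $\send(P,s')\ge0$. Now apply (b).

For (d) and (e), shift all paths of $\PP_o$. The load of $o$ stays within $u_o$, and no other load rises. The priced cost changes by $|\PP_o|p_o-\sum_{P\in\PP_o}g(P)$, and $|\PP_o|p_o\le f_o$. The change is nonnegative in case (d), and at least $-f_o-\delta$ in case (e).
\end{proof}

\subsection{The cost of closing one facility}

Let $\eta=1-2/e$. For a path $P$, define
\[
\stay(P)=p_{o(P)}-p_{s(P)}+c^*(P)-\eta\,c(P).
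\]
With $\eta=1$, this would be the exact cost of shifting $P$. The smaller value accounts for the loss in Theorem \ref{thm:buy}.

\begin{definition}
\textbf{(Plan)} A plan $\pi$ for $s\in S\setminus O$ splits each path $P$ that starts at $s$ into nonnegative fractions summing to one. A fraction $\pi(P)$ stays at $o(P)$, and a fraction $\pi(P,s')$ is sent to each $s'\in S\setminus(O\cup\{s\})$. We require $\sum_P\pi(P,s')\le u_{s'}-\ell_{s'}$ for every such $s'$. Let
\[
B(\pi)=\{o(P):\pi(P)>0\}\setminus S,\qquad
\cost(\pi)=\sum_P\Big(\pi(P)\,\stay(P)+\sum_{s'}\pi(P,s')\,\send(P,s')\Big).
\]
\end{definition}

\begin{lemma}
\label{lem:close}
For every $s\in S\setminus O$ and every plan $\pi$ for $s$, there are $r$ and $E$ such that the output of {\sc Close}$(s,r,E)$ satisfies
\[
\E[\Phi(S')]\le\Phi(S)-f_s+(1+\eps)f(B(\pi))+\cost(\pi)+\delta .
\]
\end{lemma}

\begin{proof}
The plans whose support is contained in that of $\pi$ form a transportation polytope with integer data. Passing to a cheapest vertex increases neither $\cost(\pi)$ nor $B(\pi)$, so we may assume that $\pi$ is integral.

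Let $B=B(\pi)$, and let $\Q$ be the set of paths that stay at a facility of $B$. Put $r=|\Q|$, and let $a^*_o$ be the number of paths of $\Q$ that end at $o$. Let $E$ consist of the $q$ most expensive facilities of $B$, or of all of $B$ if $|B|<q$.

We check that $B\subseteq U$. Every $o\in B\setminus E$ has $f_o\le f(E)/q$. By (\ref{eq:sandwich}), $C\le\Phi(S)$ and $\theta C^*\le\OPT\le\Phi(S)$. Hence (\ref{eq:tri}) gives $d(s,o)\le C+C^*\le3\Phi(S)$ for all $o\in B$. It follows that $a^*\in\A$, and that
\[
f(E)+\Lambda(a^*)=f(B)+\sum_{P\in\Q}\lambda_{o(P)},\qquad \phi_o\le\eps f(B)\quad\forall o\in U .
\]

Let $Z$ be the contribution to $\cost(\pi)$ of the paths outside $\Q$. Starting from $\sigma$, shift or send these paths as the plan prescribes. A facility of $S\setminus O$ stays within its capacity by the definition of a plan. A facility $o\in S\cap O$ receives at most $|\PP_o|\le u_o-\ell_o$ units. The load left at $s$ is $r$. We have thus found a feasible solution of the LP for $h(0)$, and the attempt is not skipped. Shifting a path costs at most $\stay(P)$, so
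\[
h(0)\le\Phi(S)-F+Z .
\]
If we also shift the paths of $\Q$, we get a feasible solution of the LP for $h(a^*)$. Thus
\[
h(a^*)\le\Phi(S)-F+Z+\sum_{P\in\Q}\big(p_{o(P)}-g(P)-\lambda_{o(P)}\big).
\]

Now apply Lemma \ref{lem:feasible} and Theorem \ref{thm:buy}; when $r=0$ the latter is not needed. We obtain
\begin{align*}
\E[\Phi(S')]&\le F-f_s+f(E)+\Lambda(a^*)+\frac1eh(0)+\Big(1-\frac1e\Big)h(a^*)+\eps f(B)+\delta\\
&\le\Phi(S)-f_s+(1+\eps)f(B)+Z+\sum_{P\in\Q}\Big(\frac{\lambda_{o(P)}}{e}+\Big(1-\frac1e\Big)\big(p_{o(P)}-g(P)\big)\Big)+\delta .
\end{align*}
The term of a path $P\in\Q$ that ends at $o$ equals
\[
p_o-p_s+\frac{d(s,o)}{e}+\Big(1-\frac1e\Big)\big(c^*(P)-c(P)\big).
\]
By (\ref{eq:tri}), this is at most $\stay(P)$.
\end{proof}

Call $S$ \emph{stable} if $\Phi(S\cup\{o\})\ge\Phi(S)-\delta$ for all $o\notin S$, and
\begin{equation}
\label{eq:stable}
f_s\le(1+\eps)f(B(\pi))+\cost(\pi)+3\delta
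\end{equation}
for every $s\in S\setminus O$ and every plan $\pi$ for $s$. The next claim follows from Lemma \ref{lem:close} and Markov's inequality. Its proof is in Appendix \ref{app:time}.

\begin{claim}
\label{claim:time}
{\sc LocalSearch} runs in time $N^{O(1/\eps)}$. With probability at least $1-e^{-N}$, its output is stable or has potential zero.
\end{claim}

\subsection{Bounding how often each optimal facility is opened}

We now construct the plans. For $o\in O$, let $N_o$ be the set of facilities $s\in S\setminus O$ that have spare capacity and at least one path to $o$. For $s\in N_o$, put
\[
x_{so}=|\PP_{so}|,\qquad X_{so}=x_{so}/\mu_s .
\]
If the capacity of $s$ is divided evenly among its paths, then $X_{so}$ is the part that belongs to $o$, and $\nu_sX_{so}$ is the idle amount in that part.

\begin{lemma}
\label{lem:exchange}
For each $o\in O$ there are numbers $w^o_{ss'}=w^o_{s's}\ge0$, indexed by distinct $s,s'\in N_o$, such that
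\begin{equation}
\label{eq:exchange}
w^o_{ss'}\le\nu_s\nu_{s'}\min\{X_{so},X_{s'o}\},\qquad\sum_{s'}w^o_{ss'}\le\nu_sx_{so},
\end{equation}
and such that the set $K_o=\{s\in N_o:\sum_{s'}w^o_{ss'}<\nu_sx_{so}\}$ satisfies $\sum_{s\in K_o}\nu_s<1$.
\end{lemma}

\begin{proof}
Choose a symmetric nonnegative solution of (\ref{eq:exchange}) with the largest total. For distinct $s,s'\in K_o$, the first inequality of (\ref{eq:exchange}) is tight, since otherwise $w^o_{ss'}$ could be increased. If $K_o$ is nonempty, let $s\in K_o$ minimize $X_{so}$. Then
\[
\nu_s\mu_sX_{so}=\nu_sx_{so}>\sum_{s'\in K_o\setminus\{s\}}w^o_{ss'}=\nu_sX_{so}\sum_{s'\in K_o\setminus\{s\}}\nu_{s'} .
\]
Dividing by $\nu_sX_{so}$ gives $\sum_{s'\in K_o}\nu_{s'}<\nu_s+\mu_s=1$.
\end{proof}

For each $s\in S\setminus O$ with $\nu_s>0$, define $\pi_s$ as follows. Each path $P\in\PP_{so}$ sends the fraction $w^o_{ss'}/(\nu_sx_{so})$ to each $s'\in N_o\setminus\{s\}$, and the rest stays at $o$. If $\ell_s=0$, the plan is empty.

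To see that $\pi_s$ is a plan, note that by (\ref{eq:exchange}) the total sent to $s'$ is
\[
\sum_{o:\,s,s'\in N_o}\frac{w^o_{ss'}}{\nu_s}\le\sum_{o:\,s'\in N_o}\nu_{s'}X_{s'o}=\nu_{s'}u_{s'}=u_{s'}-\ell_{s'} .
\]
Also, $o\in B(\pi_s)$ only if $s\in K_o$.

For a path $P$ that starts at such a facility $s$, let $\nu_P=\nu_s$ and $z_P=\nu_s\pi_s(P)$. For every other path, let $\nu_P=z_P=0$. Thus $0\le z_P\le\nu_P\le1$, and $z_P>0$ implies that $s(P)$ has spare capacity.

\begin{lemma}
\label{lem:idle}
If $S$ is stable, then
\[
\sum_{s\in S\setminus O}\nu_sf_s\le(1+\eps)f(O\setminus S)+\sum_P\big(z_P\,\stay(P)+2(\nu_P-z_P)\,c^*(P)\big)+3m\delta ,
\]
where the sum on the right is over all paths.
\end{lemma}

\begin{proof}
For each $s\in S\setminus O$ with $\nu_s>0$, multiply (\ref{eq:stable}) for the plan $\pi_s$ by $\nu_s$, and add the results. By Lemma \ref{lem:exchange}, each $f_o$ with $o\in O\setminus S$ receives weight at most $1+\eps$. The fractions that stay contribute $\sum_Pz_P\,\stay(P)$.

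It remains to bound the fractions that are sent. Fix $o$, and let $\bar g_s$ and $\bar c^*_s$ be the averages of $g$ and $c^*$ over $\PP_{so}$. Averaging Lemma \ref{lem:basic}(b) gives $d(o,s')+p_{s'}\le\bar g_{s'}+2\bar c^*_{s'}$. Summing over ordered pairs $(s,s')$, the paths of $\PP_o$ therefore contribute at most
\[
\sum_{s,s'}w^o_{ss'}\big(\bar g_{s'}+2\bar c^*_{s'}-\bar g_s\big)
=2\sum_s\bar c^*_s\sum_{s'}w^o_{ss'}
=2\sum_{P\in\PP_o}(\nu_P-z_P)\,c^*(P).
\]
The first equality uses the symmetry of $w^o$. The second holds because $\nu_P-z_P=\sum_{s'}w^o_{ss'}/x_{so}$ for $s\in N_o$ and $P\in\PP_{so}$.
\end{proof}

\subsection{Cost analysis}

\begin{lemma}
\label{lem:final}
If $S$ is stable, then
\[
F+\theta C\le\Big(2\theta+\frac4e+\eps\Big)F^*+3C^*+4m\delta .
\]
\end{lemma}

\begin{proof}
Let $\tau=1+\eta-\theta=2-2/e-\theta$. Since $\theta\in[4/5,1]$, we have $0<\tau<1/2$.

Split the cost of each $s\in S\setminus O$ into its used and idle parts. Exactly $\ell_s$ paths start at $s$, so the used parts sum to at most $\sum_Pp_{s(P)}$. Lemma \ref{lem:idle} bounds the idle parts, and Lemma \ref{lem:basic}(a) bounds the connection cost on cycles. Substituting the definition of $\stay(P)$, we get
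\begin{equation}
\label{eq:total}
F+\theta C\le f(O\cap S)+(1+\eps)f(O\setminus S)+\sum_{\text{paths }P}Y(P)+\theta\sum_{\text{cycles }P}c^*(P)+3m\delta,
\end{equation}
where
\[
Y(P)=(1-z_P)\,p_{s(P)}+(\theta-\eta z_P)\,c(P)+z_P\,p_{o(P)}+(2\nu_P-z_P)\,c^*(P).
\]

The first two coefficients of $Y(P)$ are at most $1-\tau z_P$. For the first this is because $\tau<1$. For the second, the difference is $(1-\theta)(1-z_P)\ge0$. Since $p_{s(P)}+c(P)=g(P)+c^*(P)$,
\begin{equation}
\label{eq:Y}
Y(P)\le(1-\tau z_P)\,g(P)+z_P\,p_{o(P)}+\big(1+2\nu_P-(1+\tau)z_P\big)\,c^*(P).
\end{equation}

Fix $o$ with $\PP_o\ne\emptyset$, and let $\bar g$ and $\bar z$ be the averages of $g(P)$ and $z_P$ over $\PP_o$. If $z_P>0$, then $s(P)$ has spare capacity. Averaging Lemma \ref{lem:basic}(c) then gives $g(P)\ge\bar g-2c^*(P)$. Consequently
\[
\sum_{P\in\PP_o}(1-\tau z_P)\,g(P)\le(1-\tau\bar z)\sum_{P\in\PP_o}g(P)+2\tau\sum_{P\in\PP_o}z_P\,c^*(P).
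\]
We also have $\sum_{P\in\PP_o}z_Pp_o\le\bar zf_o$. Summing (\ref{eq:Y}) over $\PP_o$, the total coefficient of $c^*(P)$ is $1+2\nu_P-(1-\tau)z_P\le3$. Hence
\[
\sum_{P\in\PP_o}Y(P)\le(1-\tau\bar z)\sum_{P\in\PP_o}g(P)+\bar zf_o+3\sum_{P\in\PP_o}c^*(P).
\]

Insert this in (\ref{eq:total}) and apply Lemma \ref{lem:basic}(d) and (e). The coefficient of $f_o$ is bounded as follows.
\begin{itemize}
\item If $o\in O\cap S$, it is at most $1+(1-\tau\bar z)+\bar z\le3$.
\item If $o\in O\setminus S$, it is at most $1+\eps+2(1-\tau\bar z)+\bar z=3+\eps+(1-2\tau)\bar z$.
\item If $\PP_o$ is empty, it is at most $1+\eps$.
\end{itemize}
As $\tau<1/2$ and $\bar z\le1$, each of these is at most $4-2\tau+\eps=2\theta+4/e+\eps$. Every client lies on exactly one path or cycle, so $C^*$ has coefficient at most $3$. The additive errors from Lemma \ref{lem:basic}(e) total at most $m\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
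By Lemma \ref{lem:feasible}, the current set is always feasible. By Claim \ref{claim:time}, we may assume that the output is stable. From (\ref{eq:sandwich}) we have $4m\delta=\eps\Phi(S)/2\le\eps(F+\theta C)$. Since $\OPT=F^*+\theta C^*$, Lemma \ref{lem:final} gives
\[
(1-\eps)(F+\theta C)\le\max\Big\{2\theta+\frac4e+\eps,\ \frac3\theta\Big\}\cdot\OPT .
\]
The number $\rho$ solves $\rho=6/\rho+4/e$. So at $\theta=3/\rho\approx0.9109$, both $2\theta+4/e$ and $3/\theta$ equal $\rho$. Take a rational $\theta\in[4/5,1]$ within $\eps$ of this value, and rescale $\eps$ by a constant factor.
\end{proof}

\section{Discussion}

We first point out where the analysis loses, and then mention broader questions.

The excess over $3$ comes entirely from the factor $1-1/e$ in Theorem \ref{thm:buy}. It matters when a mostly idle facility must be replaced by many small, full ones. If a fraction $3/4$ of the gain could be collected there, Lemma \ref{lem:close} would hold with $\eta=1/2$. The same calculation with $\theta=1$ would then give $3+\eps$, matching the two uniform special cases. Such a fraction is not available for general submodular functions, but our gain function comes from a metric, and {\sc Buy} makes no use of this.

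Going below $3$ appears to need a further idea. Each optimal facility is charged once for adding it, once for its used part, and once in the closing moves. A facility opened by {\sc Close} could also attract clients from elsewhere, and counting those savings would partly merge the first and third charges.

The gap to the lower bound of $1.463$ remains large. Our guarantee is relative to the integral optimum, and it would be interesting to approach it with an LP relaxation. It is also natural to ask whether pricing used capacity helps for universal facility location \cite{mp}, where the cost of a facility is an arbitrary nondecreasing function of its load.

\appendix

\medskip
\begin{center}
\textbf{\Large Appendix}
\end{center}

\section{Proofs: The gain function}
\label{app:gain}

\begin{proof}[Proof of Claim \ref{claim:gain}]
The LP is feasible for every $a\ge0$, because $u(S\setminus\{s\})\ge n-r$ and $s$ has no capacity constraint. Its value is nonincreasing and convex in the right-hand side $a$. Hence $G$ is nondecreasing and concave, with $G(0)=0$.

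To bound $G$, take an optimal solution for $h(a)$ and move all load on $U$ to $s$. This gives a feasible solution for $h(0)$. At most $n$ units move, and each raises the cost by
\[
k_{sj}-k_{oj}=d(s,j)-d(o,j)+d(s,o)\le2d(s,o)\le6\Phi(S).
\]
So $G(a)\le6n\Phi(S)$.

Submodularity is an instance of the fact that parallel arcs in a network are substitutes \cite{gp}. We include the short argument. Write $S^-=S\setminus\{s\}$. By LP duality, $h(a)$ is the maximum of
\[
\sum_j\alpha_j-\sum_{i\in S^-}u_i(v_i-v_0)-(n-r)v_0-\sum_{o\in U}a_ov_o
\]
subject to
\[
\alpha_j\le k_{sj},\qquad \alpha_j-v_i\le k_{ij}\ \ (i\in S^-\cup U),\qquad v_i\ge v_0\ \ (i\in S^-),\qquad v_o\ge0\ \ (o\in U).
\]
Each constraint bounds one variable or the difference of two. The feasible region is therefore closed under coordinatewise maximum and minimum.

Let $(\alpha,v)$ and $(\alpha',v')$ be optimal for $a$ and $a'$. Use their minimum as a dual solution for $a\vee a'$, and their maximum as a dual solution for $a\wedge a'$. The terms of the objective that do not involve $a$ are linear, so their total over the two solutions is unchanged. For each $o\in U$, the rearrangement inequality gives
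\[
\max\{a_o,a'_o\}\min\{v_o,v'_o\}+\min\{a_o,a'_o\}\max\{v_o,v'_o\}\le a_ov_o+a'_ov'_o .
\]
Thus $h(a\vee a')+h(a\wedge a')\ge h(a)+h(a')$, as required.
\end{proof}

\section{Proofs: Running time and success probability}
\label{app:time}

\begin{proof}[Proof of Claim \ref{claim:time}]
Initially $\Phi(S)\le2f(\F)+n\max_{i,j}d(i,j)$. A positive potential is at least the smallest positive number among the $f_i$ and the $d(i,j)$. Every accepted move multiplies the potential by less than $1-\xi$. So the number of iterations is at most some explicit $I$ that is polynomial in $N$ and $1/\eps$. Set $K=N+\lceil\ln I\rceil$.

An iteration considers $m^{O(1/\eps)}(n+1)$ triples $(s,r,E)$. Each run of {\sc Close} takes polynomial time, since $r\le n$ and $G$ is evaluated by solving an LP. This proves the time bound.

Consider an iteration in which $\Phi(S)>0$ and $S$ is not stable. If some addition lowers the potential by more than $\delta$, the algorithm does not stop in this iteration. Otherwise (\ref{eq:stable}) fails for some $s$ and $\pi$. Lemma \ref{lem:close} then gives $r$ and $E$ with $\E[\Phi(S')]\le\Phi(S)-2\delta$. As $\Phi(S')\ge0$, Markov's inequality shows that one run satisfies
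\[
\Pr[\Phi(S')\ge\Phi(S)-\delta]\le\frac{1-2\xi}{1-\xi}\le1-\xi .
\]
All $\lceil K/\xi\rceil$ runs fail with probability at most $e^{-K}$. By a union bound over the iterations, the algorithm stops at an unstable set of positive potential with probability at most $Ie^{-K}\le e^{-N}$.
\end{proof}

\end{document}
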